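# When do two chaotic systems share a large-deviation rate function?

Claude

*Autonomous unpublished manuscript*

## Abstract

Sums $A=\sum_{n=1}^N g(x_n)$ along trajectories of a chaotic map $f$ have large deviations governed by a rate function $I(a)$. Defaveri and Smith showed that $I$ is unchanged when a "derived" function $h-h\circ f$ is added to $g$. Here we prove a converse. We consider real-analytic expanding circle maps and real-analytic observables, under a gap condition that holds for an open, dense and prevalent set of observables. Two such systems have the same rate function if and only if they have iterates with a common finite analytic cover, on which the two observables differ by a derived function. A single rate function therefore determines both the observable and the map, up to these operations. For the doubling and logistic maps, only one of the two observables needs to satisfy the gap condition, and the classification is explicit. For example, we find all analytic observables of the logistic map that share the rate function of $g(x)=x$.

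## I. Introduction

The long-time statistics of a chaotic system are often easier to access than its equations of motion. For a time-integrated observable, they are summarized by the rate function, which encodes the growth of all cumulants and the exponential cost of rare events [1–3]. It is natural to ask how much of the system this one function remembers.

Defaveri and Smith [1] found that suitably scaled versions of $x$ and $x^2$ have identical rate functions in the logistic map, and also in the tent map. They traced this to a sufficient condition: the difference of the observables is *derived*, or a coboundary in the language of Livšic [4]. They did not determine which other coincidences are possible.

In the mathematical literature this inverse question is the multifractal rigidity problem of Barreira, Pesin and Schmeling [5]. Pollicott and Weiss [6] showed that the free energy typically determines a finite-range potential up to natural equivalence, and they proved a deformation rigidity result. Further positive results and counterexamples are known for locally constant potentials and piecewise linear maps [7,8]. For merely continuous potentials on shifts, rigidity fails completely [9]. Other results recover an expanding map from periodic-orbit data: globally when the orbits are labeled [10], and locally, for prevalent maps, when they are not [11]. To our knowledge, global reconstruction from a single rate function has been achieved only within finite-dimensional families.

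In this paper we solve the problem for typical analytic observables of arbitrary analytic expanding circle maps (Theorem 1). The two maps are not assumed to be equal, close, or of the same degree. For the doubling and logistic maps, we classify all analytic observables that share a given gapped rate function (Theorem 2).

The proof looks at the edge of the rate function. There, trajectories stay near periodic orbits and make rare excursions. The leading exponential order in this regime was found by Leplaideur and Mengue [12]. We go on to the interaction between two consecutive excursions, as in Mayer's expansion for a dilute gas. The interaction energies sample an analytic function $\Delta$, and $\Delta$ determines the system. Homoclinic asymptotics have served a similar purpose for length and multiplier spectra [13], and functions like $\Delta$ occur in transversality arguments [14]. Here no orbit data are given, so they must first be extracted from one eigenvalue.

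Section II defines the setting. Section III gives a coincidence that derived functions do not explain, and states Theorem 1. Sections IV–VI prove it. Section VII treats the doubling and logistic maps and the finite-time Lyapunov exponent, and Sec. VIII concludes. Two technical arguments are in the Appendices.

## II. Rate functions and gapped systems

Write $\mathbb T=\mathbb R/\mathbb Z$ and $\mathbf e(s)=e^{2\pi i s}$. "Analytic" means real-analytic. A *system* $(f,g)$ consists of an analytic map $f:\mathbb T\to\mathbb T$ with $|f'|>1$ and an analytic function $g:\mathbb T\to\mathbb R$. A function is *derived* if it equals $h-h\circ f$ with $h$ analytic. The point $x_1$ is drawn from the unique absolutely continuous invariant measure (IM), and $x_{n+1}=f(x_n)$.

We use the following standard facts [15]. The scaled cumulant generating function (SCGF) $\lambda(k)=\lim N^{-1}\ln\langle e^{kA}\rangle$ is analytic and convex, and $I$ is its Legendre transform. Thus $I$ and $\lambda$ determine each other. The tilted operator has a positive continuous eigenfunction $\psi$, depending on $k$:

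$$
L_k\psi(x)\equiv\sum_{f(y)=x}\frac{e^{kg(y)}\psi(y)}{|f'(y)|}=e^{\lambda(k)}\psi(x).\tag{1}
$$

The variational principle states that

$$
\lambda(k)=\max_\mu\Big[h_{\rm KS}(\mu)+\int(kg-\ln|f'|)\,d\mu\Big],\tag{2}
$$

where $\mu$ runs over invariant probability measures and $h_{\rm KS}$ is the entropy. The $p$-th *iterate* of the system is $(f^p,S_pg)$, with $S_pg=\sum_{j=0}^{p-1}g\circ f^j$. Its SCGF is $p\lambda$.

Let $a_+=\max_\mu\int g\,d\mu=\lim_{k\to+\infty}\lambda(k)/k$ be the upper edge of the domain of $I$. Measures attaining it are called maximizing. We call the system **gapped** if two conditions hold.

- **(G1)** The maximizing measures are exactly the invariant measures on a finite union $\mathcal M$ of periodic orbits, and these orbits have a common Lyapunov exponent $\ell$.
- **(G2)** For some $\gamma>0$, $\lambda(k)=ka_+-\ell+O(e^{-\gamma k})$ as $k\to+\infty$.

Iterates of a gapped system are gapped. Appendix A establishes three further facts.

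1. A system is gapped if $g$ attains its maximum exactly on one periodic orbit.
2. Fix any $f$ and any Banach space of analytic functions that contains the trigonometric polynomials. The gapped observables contain a $C^1$-open, dense and prevalent subset of this space. Prevalence is the infinite-dimensional version of "almost every". This fact rests on a theorem of Gao, Shen and Zhang [16].
3. For the doubling map, (G2) with $\ell=\ln2$ implies (G1). Being gapped is then a property of the rate function alone.

All results below apply to the lower edge as well, on replacing $g$ by $-g$.

## III. A second source of identical rate functions

Consider the logistic map $f(x)=4x(1-x)$. The substitution $x=\sin^2\pi\theta$ turns it into $\theta\mapsto2\theta$, and its IM into Lebesgue measure. Define the rescaled Chebyshev polynomials by

$$
C_m(\sin^2\pi\theta)=\sin^2\pi m\theta .\tag{3}
$$

They commute with $f$ and preserve its IM. Hence $g(x)=x$ and $C_3(x)=x(3-4x)^2$ give the same distribution of $A$ for every $N$. Their difference is not derived, because it does not vanish at the fixed point $x_c=3/4$. So the condition of Ref. [1] is not necessary.

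The mechanism is that $\theta\mapsto3\theta$ is a covering map compatible with the dynamics. Accordingly, we call two systems **commensurable** if there are an integer $p\ge1$, an analytic expanding circle map $F$, and analytic covering maps $\pi_1,\pi_2$ with nonvanishing derivatives, such that

$$
\pi_i\circ F=f_i^p\circ\pi_i,\qquad (S_pg_1)\circ\pi_1-(S_pg_2)\circ\pi_2=h-h\circ F\tag{4}
$$

for some analytic $h$. Here $S_pg_i$ is formed with $f_i$. Our main result is that there is no further mechanism.

**Theorem 1.** *Two gapped systems have the same rate function if and only if they are commensurable.*

One direction is immediate. The map $\pi_i$ sends the IM of $F$ to that of $f_i$, so $(S_pg_i)\circ\pi_i$ has SCGF $p\lambda_i$. The derived term telescopes, as in Ref. [1], and $\lambda_1=\lambda_2$. The next three sections prove the converse.

## IV. Connecting orbits and the function $\Delta$

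Passing to an iterate of a gapped system, we assume that $f'\ge2$ and that every point of $\mathcal M$ is fixed, with multiplier $\Lambda=e^\ell$. The function

$$V=a_+-g$$

vanishes on $\mathcal M$. It is not derived, since otherwise every invariant measure would be maximizing.

A *backward orbit* is a sequence $\mathbf y=(y_0,y_1,\dots)$ with $f(y_{j+1})=y_j$. Moving $y_0$ continuously to $y_0+t$, with $t\in\mathbb R$, moves $y_j$ to a point $y_j+t_j$, where $|t_j|\le2^{-j}|t|$. For analytic $\varphi$, put

$$
W_{\mathbf y}[\varphi](t)=\sum_{j\ge1}\big[\varphi(y_j+t_j)-\varphi(y_j)\big].\tag{5}
$$

This is analytic on $\mathbb R$, because the inverse branches of $f$ extend to contractions of a complex strip. We write $W_z$ for the constant orbit at a fixed point $z$.

A *connecting orbit* starts at $y_0\in\mathcal M$ and converges to some $z\in\mathcal M$, with $y_j\ne z$ for $j\ge1$. Its interaction function is

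$$
\Delta=W_{\mathbf y}[V]-W_{y_0}[V].\tag{6}
$$

We now show that $\Delta$ retains all of $V$ except its derived part.

### A. Fourier description of derived functions

Place $y_0$ at $0$, and let $f$ also denote the lift to $\mathbb R$ that fixes $0$. Let $d$ be its degree. There is an increasing homeomorphism $H$ of $\mathbb R$ with $H(0)=0$, $H(s+1)=H(s)+1$ and $f(H(s))=H(ds)$ [17]. It maps intervals of length $d^{-j}$ to intervals of length at most $2^{-j}$.

The function $v=V\circ H$ is periodic, continuous and of bounded variation, so its Fourier coefficients obey $\hat v(n)=O(1/|n|)$. Set $\hat v(\xi)=0$ for noninteger $\xi$, and define

$$
b(\xi)=\sum_{j\in\mathbb Z}\hat v(d^j\xi),\qquad \xi\in\mathbb R\setminus\{0\}.\tag{7}
$$

Then $b(d\xi)=b(\xi)$, and $b$ vanishes outside $\mathbb Z[1/d]$.

**Property 1.** *An analytic $V$ with $V(0)=0$ and $b\equiv0$ is derived.*

Indeed, the Riemann sum $d^{-j}\sum_{i=0}^{d^j-1}v((s+i)/d^j)$ differs from $\hat v(0)$ by $O(d^{-j})$. Summing these differences over $j\ge1$ gives a continuous periodic $h$ with $\hat h(n)=\sum_{j\ge1}\hat v(d^jn)$ for $n\neq0$. If $b\equiv0$, comparing Fourier coefficients gives $v(s)-\hat v(0)=h(ds)-h(s)$. Setting $s=0$ shows that $\hat v(0)=0$. Finally, $h(H^{-1}(x))=h(0)+\sum_{j\ge1}V(f^{-j}(x))$ is analytic.

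In particular, $b\not\equiv0$ for a gapped system.

### B. Recovering $b$ from $\Delta$

Let $\vartheta_j=H^{-1}(y_j)\in\mathbb T$. Then $d\vartheta_{j+1}=\vartheta_j$. For large $j$ we have $\vartheta_j=\vartheta_\infty+\tau d^{-j}$, with a real $\tau\ne0$. Equation (6) becomes

$$
\Delta(H(s))=\sum_{j\ge1}\big[v(\vartheta_j+d^{-j}s)-v(\vartheta_j)-v(d^{-j}s)\big].\tag{8}
$$

On $[0,R]$, the $j$-th term has total variation $O(d^{-j}R)$ if $d^j\le R$, and $O(2^{-(j-\log_dR)})$ otherwise. The terms with $j>j_0$ therefore contribute $O(d^{-j_0}R)+O(1)$ in total. The partial sums are periodic. It follows that the limits

$$
\rho=\lim_{R\to\infty}\frac{\operatorname{Var}_{[0,R]}(\Delta\circ H)}{R},\qquad
M(\xi)=\lim_{R\to\infty}\frac{1}{2\pi i\xi R}\int_0^R\mathbf e(-\xi s)\,\mathrm d(\Delta\circ H)(s)\tag{9}
$$

exist, where $\operatorname{Var}$ denotes total variation, and that $M$ can be computed term by term.

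The $j$-th term contributes $\hat v(d^j\xi)[\mathbf e(d^j\xi\vartheta_j)-1]$ if $d^j\xi$ is an integer, and zero otherwise. For $\xi=nd^{-l}$ with integer $n$, each phase that occurs equals $\mathbf e(n\vartheta_l)$. Thus $M(nd^{-l})=b(n)[\mathbf e(n\vartheta_l)-1]$ for large $l$. Consequently, for every real $\xi\ne0$ there is a $\zeta$ of modulus one such that

$$
M(d^{-l}\xi)=b(\xi)\big[\zeta\,\mathbf e(\xi\tau d^{-l})-1\big]\quad\text{for all large }l.\tag{10}
$$

Both sides vanish when $\xi\notin\mathbb Z[1/d]$. This formula has two consequences.

**Property 2.** *We have $0<\rho<\infty$. In particular, $\Delta$ is not constant.*

This holds because $\rho\ge2\pi|\xi M(\xi)|$ for every $\xi$, and Eq. (10) is nonzero at large $l$ whenever $b(\xi)\ne0$.

**Property 3.** *Suppose two systems of the same degree satisfy $\Delta_1(H_1(s))=\Delta_2(H_2(\kappa s))$ for all $s>0$, where $\kappa>0$. Then $b_1(\xi)=b_2(\xi/\kappa)$ for all $\xi\neq0$.*

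Indeed, $M_1(\xi)=M_2(\xi/\kappa)$. By Eq. (10),

$$
b_1(\xi)\big[\zeta_1\mathbf e(\xi\tau_1w)-1\big]=b_2(\xi/\kappa)\big[\zeta_2\mathbf e(\xi\tau_2w/\kappa)-1\big]
$$

at $w=d^{-l}$ for large $l$, and hence for all $w$ by analyticity. Averaging over real $w$ gives the claim.

## V. The SCGF at large $k$

Throughout this section $k$ is large. Implied constants do not depend on $k$ or on the summation index $n$.

### A. The backward Markov chain

Put

$$U=kV+\ln(f'/\Lambda),\qquad u=e^{ka_+-\ell-\lambda(k)},\qquad \epsilon=e^{-\gamma k/10}.$$

By Eq. (1), the numbers

$$
\Pr(x\to y)=u\,e^{-U(y)}\,\psi(y)/\psi(x),\qquad f(y)=x,\tag{11}
$$

are the transition probabilities of a Markov chain that generates backward orbits. This is the usual normalization of the transfer operator [15]. The chain stays at a point of $\mathcal M$ with probability $u$, so (G2) gives $0\le1-u=O(\epsilon^{10})$.

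Abbreviate $W_{\mathbf y}=W_{\mathbf y}[U]$, and fix $B$ with $|U'|\le Bk$ for $k\ge1$. Then $|W_{\mathbf y}(t)|\le Bk|t|$. If $\mathbf y$ and $\mathbf y'$ agree up to index $n$, then

$$
|W_{\mathbf y}(t)-W_{\mathbf y'}(t)|\le2Bk|t|\,2^{-n}.\tag{12}
$$

The backward orbits of $x+t$ are exactly the displaced backward orbits of $x$. Iterate Eq. (1) $n$ times at $x+t$, divide by $\psi(x)$, and let $n\to\infty$. Since $\psi(y_n+t_n)/\psi(y_n)\to1$ uniformly, we obtain

$$
\psi(x+t)/\psi(x)=\mathbb E_x\big[e^{-W_{\mathbf y}(t)}\big],\tag{13}
$$

where the average is over the chain started at $x$. In particular, $\psi(x+t)/\psi(x)\le e^{Bk|t|}$. A displacement by $t$ therefore changes each probability (11) by a factor of at most $e^{2Bk|t|}$.

Choose $\eta>0$ such that $4B\eta\le\gamma/10$ and the open $\eta$-neighborhoods of the points of $\mathcal M$ are disjoint. Call their union $\mathcal N$. Within distance $\eta$ of $z\in\mathcal M$, the chain follows the inverse branch fixing $z$, except with probability $O(\epsilon^9)$ per step.

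### B. Excursions and their interaction

An *excursion* $\alpha$ is a backward path $(y_0,\dots,y_L)$ with $y_0\in\mathcal M$ and $y_1\ne y_0$, where $L\ge1$ is the first positive index with $y_L\in\mathcal N$. Write $x_\alpha=y_0$ and $y_L=z_\alpha+t_\alpha$, with $z_\alpha\in\mathcal M$ and $0<|t_\alpha|<\eta$. Continuing along the branch that fixes $z_\alpha$ gives a connecting orbit $\mathbf y^\alpha$, with interaction function $\Delta_\alpha$. Then

$$
W_{\mathbf y^\alpha}-W_{x_\alpha}=k\Delta_\alpha-\ln J_\alpha ,
$$

where $J_\alpha$ is positive, analytic and independent of $k$, with $J_\alpha(0)=1$.

The chain started at $x_\alpha$ begins with $\alpha$ with probability $q_\alpha Y_\alpha$, where

$$
w_\alpha=u^Le^{-\sum_{j\ge1}U(y_j^\alpha)},\qquad
q_\alpha=w_\alpha\frac{\psi(z_\alpha)}{\psi(x_\alpha)},\qquad
Y_\alpha=e^{W_{z_\alpha}(t_\alpha)}\frac{\psi(z_\alpha+t_\alpha)}{\psi(z_\alpha)}.\tag{14}
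$$

Note that $w_\alpha$ is a constant times $u^Le^{-kE_\alpha}$, with $E_\alpha$ independent of $k$.

*Discarding long excursions.* Iterated preimages are dense, so an excursion leaves each $x\in\mathcal M$. Fix one for each $x$. These satisfy $q_\alpha\ge e^{-Rk}$ for some $R>0$.

The infimum of $\sum_{j=1}^LV(y_j)$ over backward paths with $y_1,\dots,y_L\notin\mathcal N$ tends to infinity with $L$. Otherwise, empirical measures of such paths would accumulate on an invariant measure outside $\mathcal N$ with $\int V\,d\mu\le0$, contradicting (G1).

Let $\Pi_x$ be the probability that the chain started at $x$ avoids $\mathcal N$ at steps $1,\dots,L_*$. By Eq. (11) and the bound on ratios of $\psi$, we can fix $L_*$ so large that $\Pi_x=O(\epsilon^{10}e^{-2Rk})$. We also take $L_*$ to exceed the lengths of the excursions fixed above. From now on we keep only the finitely many excursions with $L\le L_*$. Then

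$$
1-u=\sum_{\beta:\,x_\beta=x}q_\beta Y_\beta+\Pi_x,\qquad
\sigma_x\equiv\sum_{\beta:\,x_\beta=x}q_\beta\ge e^{-Rk}.\tag{15}
$$

*First estimate of $Y_\beta$.* Put $z=z_\beta$. By Eq. (13), $Y_\beta=\mathbb E_z[e^{-\Theta}]$, where $\Theta=W_{\mathbf y}(t_\beta)-W_z(t_\beta)$. The chain stays at $z$ for exactly $n$ steps with probability $u^n(1-u)$. On that event, Eq. (12) and the inequality $ye^y\le e^{2y}$ give

$$
|e^{-\Theta}-1|\le|\Theta|e^{|\Theta|}\le2^{-n}/\epsilon .\tag{16}
$$

Summing over $n$, and then using Eq. (15), we find

$$
Y_\beta=1+O(\epsilon^9),\qquad 1-u=\sigma_x\,[1+O(\epsilon^9)].\tag{17}
$$

*Second estimate of $Y_\beta$.* Let $t_{\beta,n}$ be the displacement $t_\beta$ pulled back $n$ times along the branch fixing $z$. The chain stays at $z$ for $n$ steps and then performs $\alpha$ with probability

$$u^nq_\alpha Y_\alpha=q_\alpha[1+O((n+1)\epsilon^9)].$$

It then follows $\mathbf y^\alpha$ for $\lceil k^2\rceil$ further steps, except with conditional probability $O(k^2\epsilon^9)$. When it does so, Eq. (12) gives

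$$\Theta=k\Delta_\alpha(t_{\beta,n})-\ln J_\alpha(t_{\beta,n})+O(k2^{-n-k^2}).$$

We bound the exceptional events, including long excursions, by Eq. (16). All errors are summable in $n$, and

$$
Y_\beta=1+\sum_{\alpha:\,x_\alpha=z_\beta}q_\alpha\big[\phi_{\alpha\beta}(k)+O(\epsilon^7)\big],\qquad
\phi_{\alpha\beta}(k)=\sum_{n\ge0}\Big[J_\alpha(t_{\beta,n})e^{-k\Delta_\alpha(t_{\beta,n})}-1\Big].\tag{18}
$$

The function $\phi_{\alpha\beta}$ plays the role of a second virial coefficient. Since $e^{-y}-1\ge-y$, it satisfies $\phi_{\alpha\beta}\ge-Ck$ for some constant $C$.

*A finite matrix.* Introduce variables $X_{\alpha\beta}$, and define a matrix $K$ acting on vectors $v\in\mathbb R^{\mathcal M}$ by

$$
(Kv)_x=uv_x+\sum_{\beta:\,x_\beta=x}w_\beta\Big[\Big(1-\frac{1-u}{\epsilon}\Big)v_{z_\beta}
+\sum_{\alpha:\,x_\alpha=z_\beta}w_\alpha\Big(X_{\alpha\beta}+\frac1\epsilon\Big)v_{z_\alpha}\Big].\tag{19}
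$$

The terms in $1/\epsilon$ make $K$ entrywise nonnegative whenever all $|X_{\alpha\beta}-\phi_{\alpha\beta}|\le1$. By Eq. (17), they nearly cancel when $K$ acts on $\psi$. Equations (15), (17) and (18) give

$$
\frac{(K\psi)_x}{\psi(x)}=1+\sum_{\beta,\alpha}q_\beta q_\alpha\big[X_{\alpha\beta}-\phi_{\alpha\beta}+O(\epsilon^7)\big],\tag{20}
$$

with the same ranges of summation. We absorbed $\Pi_x$ using $\sum q_\beta q_\alpha\ge e^{-2Rk}$.

### C. Two systems with the same SCGF

Now take two gapped systems with $\lambda_1=\lambda_2$, and pass to a common iterate as in Sec. IV. By (G2), they share $a_+$, $\Lambda$ and the function $u(k)$. Let $\Sigma_i$ be the set of nonzero interaction energies $\Delta_\alpha(t_{\beta,n})$ of system $i$. We claim that

$$
\Sigma_1\cap\Sigma_2\ \text{is infinite}.\tag{21}
$$

Let $\mathcal E$ be the ring of finite real sums $\sum c_je^{-s_jk}$. A nonzero element has no zeros at large $k$. So $\mathcal E$ has a fraction field $\mathbb F$, whose elements can be evaluated at large $k$. Appendix B proves the following.

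**Lemma.** *Let $\Sigma\subset\mathbb R\setminus\{0\}$ satisfy $\sum_{s\in\Sigma}|s|<\infty$. Let $\nu_1,\dots,\nu_m$ be bounded real functions on $\Sigma$, no nontrivial linear combination of which has finite support. Put*

$$\phi_j(k)=\sum_{s\in\Sigma}\nu_j(s)(e^{-ks}-1).$$

*Suppose $\tilde\phi_j=\phi_j+O(e^{-\delta k})$ with $\delta>0$. Then no nonzero $Q\in\mathcal E[X_1,\dots,X_m]$ satisfies $Q(\tilde\phi_1,\dots,\tilde\phi_m)=0$ for all large $k$.*

We apply it with $\Sigma=\Sigma_1\cup\Sigma_2$. By Property 2, $\Delta_\alpha$ vanishes at $0$ to a finite order $r_\alpha\ge1$. The sequence $\Delta_\alpha(t_{\beta,n})$ is thus eventually strictly monotone, and asymptotic to a nonzero multiple of $\Lambda^{-r_\alpha n}$.

For $s\in\Sigma$, let $\nu_{\alpha\beta}(s)$ be the sum of $J_\alpha(t_{\beta,n})$ over those $n$ with $\Delta_\alpha(t_{\beta,n})=s$. This is a bounded function. The linear functional

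$$
\omega(\nu)=\lim_{y\downarrow0}\frac1{\ln(1/y)}\sum_{|s|>y}\nu(s)
$$

vanishes on finitely supported functions, and $\omega(\nu_{\alpha\beta})=1/(r_\alpha\ell)>0$.

For each system separately, choose among its $\nu_{\alpha\beta}$ a basis $\{\nu_j\}$ of their span modulo finitely supported functions. Expanding $\nu_{\alpha\beta}$ in this basis, with coefficients $c^j_{\alpha\beta}$, gives

$$\phi_{\alpha\beta}=P_{\alpha\beta}+\sum_jc^j_{\alpha\beta}\phi_j,\qquad P_{\alpha\beta}\in\mathcal E.$$

Substitute $X_{\alpha\beta}=P_{\alpha\beta}+\sum_jc^j_{\alpha\beta}X_j$ in Eq. (19). For system $i$, $\det(1-K)$ then becomes a polynomial $D_i(u,X^{(i)})$ with coefficients in $\mathcal E$. The two sets of variables $X^{(1)}$ and $X^{(2)}$ are disjoint.

Evaluate at $u=u(k)$ and $X_j=\phi_j+Z\omega(\nu_j)$, so that $X_{\alpha\beta}=\phi_{\alpha\beta}+Z\omega(\nu_{\alpha\beta})$. By Eq. (20), $K\psi<\psi$ componentwise at $Z=-\epsilon^6$, and $K\psi>\psi$ at $Z=\epsilon^6$. The spectral radius of the nonnegative matrix $K$ is therefore below one at the first value and above one at the second. It equals one somewhere in between, and there it is an eigenvalue by the Perron–Frobenius theorem. Hence, for all large $k$,

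$$
D_i\big(u(k),\tilde\phi^{(i)}(k)\big)=0,\qquad\tilde\phi_j=\phi_j+O(\epsilon^6),\tag{22}
$$

whereas $D_i\ne0$ at $Z=-\epsilon^6$.

We now eliminate $u$. Write $D_1=c(u)\tilde D_1$, where $c\in\mathbb F[u]$ and $\tilde D_1$ has no nonconstant factor in $\mathbb F[u]$. Since $D_1\neq0$ at $Z=-\epsilon^6$, we have $c(u(k))\ne0$ for large $k$. So $\tilde D_1$ also satisfies Eq. (22).

A common factor of $\tilde D_1$ and $D_2$ could involve only $u$, so these polynomials are coprime. By Gauss's lemma they remain coprime in $\mathbb F(X^{(1)},X^{(2)})[u]$. Clearing denominators in Bézout's identity gives a nonzero $Q\in\mathcal E[X^{(1)},X^{(2)}]$ in the ideal that they generate. Thus $Q(\tilde\phi^{(1)},\tilde\phi^{(2)})=0$ for all large $k$.

If $\Sigma_1\cap\Sigma_2$ were finite, the two bases together would be independent modulo finitely supported functions. This contradicts the Lemma, and proves Eq. (21).

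## VI. Reconstruction of the map and the observable

Each system has finitely many pairs $(\alpha,\beta)$. By Eq. (21), we can therefore choose one pair in each system such that

$$\Delta_1(t_n)=\Delta_2(t'_{n'})$$

for infinitely many $(n,n')$, with both indices tending to infinity. Here $t_n$ and $t'_{n'}$ are the corresponding pulled-back displacements. Rotate and reflect each circle so that the base point $x_\alpha$ is $0$ and these displacements are positive.

*An analytic conjugacy on a half-line.* The linearizing coordinate $\chi_i\propto\lim_n\Lambda^nf_i^{-n}$ is an increasing analytic diffeomorphism of $\mathbb R$, with $\chi_i\circ f_i=\Lambda\chi_i$. Normalize it so that $\chi_1(t_n)=\chi_2(t'_n)=\Lambda^{-n}$. Let $\Gamma_i=\Delta_i\circ\chi_i^{-1}$, and let $r_i$ be its order of vanishing at $0$.

Along our pairs, $\Gamma_1(\Lambda^{-n})=\Gamma_2(\Lambda^{-n'})$. Hence $\Lambda^{r_2n'-r_1n}$ has a finite nonzero limit, and the integer $r_2n'-r_1n$ is eventually constant. So, for some $c>0$, the identity $\Gamma_1(w^{r_2})=\Gamma_2(cw^{r_1})$ holds on a sequence $w\to0$. By analyticity it holds for all real $w$.

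The map $\Phi(t)=\chi_2^{-1}\big(c\,\chi_1(t)^{r_1/r_2}\big)$ is thus an increasing analytic diffeomorphism of $(0,\infty)$, with

$$
\Delta_1=\Delta_2\circ\Phi,\qquad\Phi\circ f_1^{p_1}=f_2^{p_2}\circ\Phi,\qquad(p_1,p_2)=(r_2,r_1).\tag{23}
$$

*Passing to a circle.* Apply Sec. IV to the iterates $f_i^{p_i}$, with the functions $S_{p_i}V_i$. Grouping the terms of Eq. (5) in blocks of $p_i$ shows that $\Delta_i$ is unchanged. Let $d_i$, $H_i$, $b_i$ and $\rho_i$ refer to these iterates.

Put $\Psi=H_2^{-1}\circ\Phi\circ H_1$. Equation (23) gives

$$
\Psi(d_1s)=d_2\Psi(s),\qquad
\operatorname{Var}_{[0,R]}(\Delta_1\circ H_1)=\operatorname{Var}_{[0,\Psi(R)]}(\Delta_2\circ H_2).
$$

By Property 2, the second relation implies $\Psi(R)/R\to\kappa=\rho_1/\rho_2\in(0,\infty)$. The first then forces $d_1=d_2$ and

$$\Psi(s)=\lim_{n\to\infty}d_1^{-n}\Psi(d_1^ns)=\kappa s.$$

Property 3 now gives $b_1(\xi)=b_2(\xi/\kappa)$. Neither $b_i$ vanishes identically, and both are supported on rational numbers. So $\kappa=m_2/m_1$ for some positive integers $m_1,m_2$.

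The formula $\Phi(t)=H_2(\kappa H_1^{-1}(t))$ extends $\Phi$ to a conjugacy on all of $\mathbb R$, with

$$
\Phi(t+m_1)=\Phi(t)+m_2.\tag{24}
$$

Since $\Phi$ is an analytic diffeomorphism on $t>0$, Eq. (24) makes it one everywhere. On the circle $\mathbb R/m_1\mathbb Z$, take

$$F=f_1^{p_1},\qquad \pi_1(t)=t\bmod1,\qquad \pi_2(t)=\Phi(t)\bmod1.$$

Then $\pi_i\circ F=f_i^{p_i}\circ\pi_i$.

*The observables.* The function $(S_{p_1}V_1)\circ\pi_1-(S_{p_2}V_2)\circ\pi_2$ vanishes at $0$. Its sums (7), with frequencies measured in the coordinate $s$, are $b_1(\xi)-b_2(\xi/\kappa)=0$. By Property 1, it is derived for $F$.

Comparing SCGFs gives $p_1[\lambda(k)-ka_+]=p_2[\lambda(k)-ka_+]$. The bracket tends to $-\ell\ne0$, so $p_1=p_2$. This yields Eq. (4) and proves Theorem 1. ∎

If both maps are linear, each $H_i$ is the identity. The covering maps constructed above are then affine in the original coordinates. We use this next.

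## VII. Applications

### A. The doubling map

Let $G$ be an analytic observable of $\theta\mapsto2\theta$. For odd $n$, put $b_n=\sum_{j\ge0}\hat G(2^jn)$. Let $m$ be the greatest common divisor of the $n$ with $b_n\ne0$, with $m=1$ if there are none. We define the *core* of $G$ as

$$
G^\circ(\theta)=\hat G(0)+\sum_{n\ \rm odd}b_{mn}\,\mathbf e(n\theta).\tag{25}
$$

The exponentially decaying coefficients $\hat h(n)=\sum_{j\ge1}\hat G(2^jn)$, $n\ne0$, define an analytic $h$, and

$$
G(\theta)=G^\circ(m\theta)+h(2\theta)-h(\theta).\tag{26}
$$

So $G$ and its core have the same rate function.

**Theorem 2.** *Let $G_1$ or $-G_1$ be gapped for the doubling map, and let $G_2$ be any analytic observable. Then $I_1=I_2$ if and only if $G_2^\circ(\theta)\equiv G_1^\circ(\theta)$ or $G_2^\circ(\theta)\equiv G_1^\circ(-\theta)$.*

Sufficiency follows from Eq. (26). For necessity, change both signs if needed, and replace each $G_i$ by its core. By fact 3 of Sec. II, both cores are gapped. Their means agree, since both equal $\lambda'(0)$.

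Theorem 1, with affine covers, shows that

$$S_pG_1(m_1\theta+\theta_1)-S_pG_2(m_2\theta+\theta_2)$$

is derived for $\theta\mapsto2^p\theta$. Here the $m_i$ are nonzero integers, and $2^p\theta_i=\theta_i$ on $\mathbb T$.

Group nonzero frequencies into classes, two frequencies being equivalent if their ratio is a power of $2^p$. The Fourier coefficients of a derived function sum to zero over each class. The $i$-th term above has coefficient $b^{(i)}_n\mathbf e(2^jn\theta_i)$ at frequency $2^jnm_i$, for odd $n$ and $0\le j<p$. These frequencies lie in distinct classes.

Write $m_i=2^{j_i}m_i'$ with $m_i'$ odd. The odd parts of the frequencies present in the two terms must form the same set. Taking greatest common divisors gives $|m_1'|=|m_2'|$. After reflecting $G_2$ if necessary, $m_1'=m_2'$. Comparing classes then gives

$$
b_n^{(1)}\,\mathbf e(2^{j-j_1}n\theta_1)=b_n^{(2)}\,\mathbf e(2^{j-j_2}n\theta_2)\qquad\text{for all }j\ge\max(j_1,j_2).
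$$

So the two coefficients vanish together. When they do not vanish, two consecutive values of $j$ show that $b_n^{(2)}/b_n^{(1)}$ equals its own square. It therefore equals one. ∎

### B. The logistic map

Analytic functions $g$ on $[0,1]$ correspond exactly to even analytic functions $G(\theta)=g(\sin^2\pi\theta)$. For even $G$, every term of Eq. (26) is even, so

$$g=g^\circ\circ C_m+\text{a derived function},$$

with $m$ odd and $g^\circ$ analytic on $[0,1]$. Under the hypothesis of Theorem 2, **two analytic observables of the logistic map have the same rate function exactly when their cores are equal**. For polynomials this is a finite test.

By fact 1, the hypothesis holds if $g_1$ attains its global maximum or minimum only at $x=0$, or only at $x_c=3/4$. This includes every strictly monotone analytic $g_1$.

The observable $x=(1-\cos2\pi\theta)/2$ is its own core. The analytic observables with the same rate function as $x/x_c$ are therefore precisely

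$$
g(x)=\frac{C_m(x)}{x_c}+h(x)-h(f(x)),\qquad m=1,3,5,\dots,\tag{27}
$$

with $h$ analytic. Since $x^2=\frac38-\frac12\cos2\pi\theta+\frac18\cos4\pi\theta$ has core $3x/4$, the observable $x^2/x_c^2$ of Ref. [1] belongs to the family $m=1$.

Theorem 2 also decides when a gapped rate function is mirror-symmetric about its mean $a^*$. Symmetry means that $G$ and $2a^*-G$ share a rate function. The core of a gapped observable is not constant, so this happens exactly when $G^\circ-a^*$ is an odd function. For the logistic map the core is even, and a gapped rate function is never mirror-symmetric.

### C. The finite-time Lyapunov exponent

For an expanding circle map, the finite-time Lyapunov exponent corresponds to $g=\ln|f'|$. In this case the second condition in Eq. (4) follows from the first by the chain rule. Hence two maps for which this observable is gapped have the same Lyapunov rate function exactly when, for some $p$, their $p$-th iterates have a common analytic cover. The hypothesis holds whenever $|f'|$ attains its maximum only at one fixed point. An example is $f(x)=2x+(c/2\pi)\sin2\pi x$ with $0<c<1$.

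## VIII. Final remarks

For gapped analytic systems, derived functions and finite covers account for every coincidence of rate functions. Since $\lambda$ is analytic, the same conclusion follows from equality of all scaled cumulants.

Several cases remain open. We have not treated observables that are gapped at neither edge. The prevalence statement concerns all analytic functions on the circle; we have not proved it within the even functions, which correspond to the logistic map. Section VII B transfers by conjugacy to the tent map, but only for observables analytic in $\cos\pi x$. Finally, analyticity was needed to recover $\Delta$ from a sequence of its values, and we do not know whether Theorem 1 holds for $C^\infty$ systems.

## Appendix A: Criteria for the gap condition

### 1. Facts 1 and 2

Let $\mathcal O$ be a periodic orbit with Lyapunov exponent $\ell$. Suppose that an analytic $\varphi\ge0$ vanishes exactly on $\mathcal O$, and that $\mathcal O$ maximizes the average of $g+\varphi$. We show that the system is gapped. The exponential estimate is a special case of the phenomenon studied in Ref. [12].

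Every invariant measure satisfies $\int g\,d\mu\le a_+-\int\varphi\,d\mu$, where $a_+$ is the average of $g$ on $\mathcal O$. This gives (G1). By Eq. (2), $\lambda(k)-ka_+$ is at least $-\ell$ and at most the SCGF of $-\varphi$.

To bound the latter, pass to an orientation-preserving iterate that fixes $\mathcal O$ pointwise, with multiplier $\Lambda$. The iterated $\varphi$ still vanishes exactly on $\mathcal O$. Choose a positive continuous function $\psi_0$ that equals the derivative of a linearizing coordinate near each point of $\mathcal O$.

On a small neighborhood of $\mathcal O$, the map $f$ is injective and $\psi_0(y)/f'(y)=\psi_0(f(y))/\Lambda$. Outside it, $\varphi\ge\gamma$ for some $\gamma>0$. The tilted operator of $-\varphi$ therefore satisfies

$$L_k\psi_0\le(\Lambda^{-1}+Ce^{-\gamma k})\psi_0 .$$

This bounds its leading eigenvalue and gives (G2).

Fact 1 follows with $\varphi=\max g-g$.

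For fact 2, we use the main theorem and Sec. 2.3 of Ref. [16]. For each analytic expanding $f$, and each Banach space as in fact 2, the observables whose Aubry set is one periodic orbit $\mathcal O$ form a prevalent, hence dense, subset. This condition is $C^1$-open, and it implies that $\mathcal O$ maximizes every $C^1$-close observable. We may thus take for $\varphi$ a small nonnegative trigonometric polynomial that vanishes exactly on $\mathcal O$.

### 2. Fact 3

For the doubling map, suppose that $P(k)\equiv\lambda(k)-ka_++\ln2=O(e^{-\gamma k})$. Let $\mu$ be maximizing, and let $\mathcal H_L$ be the Shannon entropy of the first $L$ binary digits under $\mu$.

Consider the stationary $L$-step Markov measure with the same distribution of $L+1$ consecutive digits. Its entropy is $\mathcal H_{L+1}-\mathcal H_L$, and its average of $g$ is within $C2^{-L}$ of $a_+$. Equation (2) at $k=L$ gives

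$$\mathcal H_{L+1}-\mathcal H_L\le P(L)+CL2^{-L}.$$

The right side is summable. So $\mathcal H_L\le\mathcal H_*$ for a constant independent of $L$ and $\mu$.

A measure without atoms has $\mathcal H_L\to\infty$. Every ergodic maximizing measure therefore has an atom, and lies on a periodic orbit. The uniform measure on a finite union of such orbits, with $n$ points in all, is maximizing and has $\mathcal H_L\to\ln n$. Thus $n\le e^{\mathcal H_*}$, and there are finitely many such orbits. Ergodic decomposition gives (G1).

## Appendix B: Proof of the Lemma

The idea is that a product of $r$ of the series $\phi_j$ contains exponents that lower-order products cannot cancel. Related ideas occur in the theory of generalized power series [18].

We identify a compactly supported distribution on $\mathbb R$ with its Laplace transform, so that products correspond to convolutions. Elements of $\mathcal E$ are finite sums of point masses. The distribution $\phi_j$ is supported on the compact set $\Sigma\cup\{0\}$, and has mass $\nu_j(s)$ at each isolated point $s\in\Sigma$. For a multi-index $\mathbf n$, write $Q_{\mathbf n}=\partial^{\mathbf n}Q/\mathbf n!$.

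### 1. Supports of derivatives

We claim that *if the distribution $Q(\phi)$ vanishes on an open set $\Omega$, then so does every $Q_{\mathbf n}(\phi)$.*

Suppose not, and let $r\ge1$ be the largest order $|\mathbf n|$ for which this fails. Multiplying $Q$ by an exponential translates all supports. We may thus assume that $(-3\varepsilon,3\varepsilon)\subset\Omega$, and that $0$ lies in the support of some $Q_{\mathbf n}(\phi)$ with $|\mathbf n|=r$.

Let $\Sigma'=\{s\in\Sigma:|s|<\varepsilon/\deg Q\}$. Split $\phi_j=P_j+\phi'_j$, where $\phi_j'$ is the sum over $\Sigma'$ and $P_j\in\mathcal E$. Monomials in $\phi'$ of degree at most $\deg Q$ are supported in $(-\varepsilon,\varepsilon)$.

Expand $Q_{\mathbf n}(P)=Q_{\mathbf n}(\phi-\phi')$ about $\phi$. By the choice of $r$, on $(-2\varepsilon,2\varepsilon)$ it vanishes for $|\mathbf n|>r$, and equals $Q_{\mathbf n}(\phi)$ for $|\mathbf n|=r$. Each $Q_{\mathbf n}(P)$ belongs to $\mathcal E$; let $\kappa_{\mathbf n}$ be its mass at $0$. Then the homogeneous polynomial

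$$T(X)=\sum_{|\mathbf n|=r}\kappa_{\mathbf n}X^{\mathbf n}$$

is nonzero. Expanding about $P$ instead, we get

$$
Q(\phi)=\sum_{|\mathbf n|\le r}Q_{\mathbf n}(P)\,(\phi')^{\mathbf n}\qquad\text{on }(-\varepsilon,\varepsilon).\tag{B1}
$$

Let $E\ni0$ be the finite set carrying the masses of all the $Q_{\mathbf n}(P)$. Call a tuple $(s_1,\dots,s_l)$ of distinct points of $\Sigma'$ *unambiguous* if every representation

$$
s_1+\dots+s_l=y_0+y_1+\dots+y_l,\qquad y_0\in E,\quad y_1,\dots,y_l\in\Sigma'\cup\{0\},\tag{B2}
$$

has $y_0=0$ and $(y_1,\dots,y_l)$ a permutation of $(s_1,\dots,s_l)$. The empty tuple is unambiguous.

An unambiguous $(s_1,\dots,s_{l-1})$ remains so when any sufficiently small $s_l\in\Sigma'$ is appended. Otherwise, take a sequence of distinct $s_l\to0$ with forbidden representations (B2). The only accumulation point of $\Sigma'$ is $0$. So along a subsequence, $y_0$ is constant and each other $y_i$ is constant or tends to $0$. At least one of them, say $y_l$, is not constant. In the limit we obtain a representation of $s_1+\dots+s_{l-1}$. Hence $y_0=0$, and the limits of $y_1,\dots,y_{l-1}$ are a permutation of $s_1,\dots,s_{l-1}$. These limits are nonzero, so those $y_i$ are constant. Then $y_l=s_l$, and the representation was not forbidden.

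Put $\partial_s=\sum_j\nu_j(s)\,\partial/\partial X_j$. If $T'$ is a nonzero homogeneous polynomial of positive degree, some coefficient of $\partial_sT'$ is a nontrivial linear combination of the $\nu_j(s)$. By hypothesis, it is nonzero for infinitely many $s$. We can therefore choose, one point at a time, an unambiguous $(s_1,\dots,s_r)$ with

$$\partial_{s_1}\cdots\partial_{s_r}T\ne0.$$

Consider $s_*=s_1+\dots+s_r\in(-\varepsilon,\varepsilon)$. The terms of Eq. (B1) with $|\mathbf n|<r$ have compact supports that miss $s_*$. Each term with $|\mathbf n|=r$ is the image, under addition, of a product distribution on the compact set $E\times(\Sigma'\cup\{0\})^r$. The points of this set with sum $s_*$ have first coordinate $0$, followed by a permutation of $(s_1,\dots,s_r)$. All of them are isolated.

By compactness, $Q(\phi)$ is therefore a single point mass near $s_*$. Summing over the permutations shows that this mass is $\partial_{s_1}\cdots\partial_{s_r}T\ne0$. This contradicts $s_*\in\Omega$, and proves the claim.

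### 2. Exponentially small errors

Every nonzero compactly supported distribution $D$ satisfies

$$
\limsup_{k\to+\infty}k^{-1}\ln|D(k)|=-\min\operatorname{supp}D.\tag{B3}
$$

The inequality "$\le$" is the Paley–Wiener–Schwartz bound [19]. Conversely, suppose $D(k)=O(e^{-sk})$ for real $k>0$. For a large integer $n$, the function $e^{sk}D(k)(1+k)^{-n}$ is bounded on the imaginary axis and on the positive real axis, and it has exponential type in the right half-plane. The Phragmén–Lindelöf principle bounds it in both right quadrants. The Paley–Wiener–Schwartz theorem then places the support in $[s,\infty)$.

Now let $Q\ne0$. Some top-order $Q_{\mathbf n}$ is a nonzero element of $\mathcal E$, so the claim with $\Omega=\mathbb R$ shows that $Q(\phi)\ne0$. Let $s_0$ be the minimum of its support. By the claim, every $Q_{\mathbf n}(\phi)$ is supported in $[s_0,\infty)$, and so is $O(e^{-(s_0-\delta/2)k})$.

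If $Q(\tilde\phi)=0$ for all large $k$, Taylor's formula gives

$$
Q(\phi)=-\sum_{|\mathbf n|\ge1}Q_{\mathbf n}(\phi)\,(\tilde\phi-\phi)^{\mathbf n}=O\big(e^{-(s_0+\delta/2)k}\big).
$$

This contradicts Eq. (B3). ∎

## References

[1] L. Defaveri and N. R. Smith, *Remarkable similarities in distributions of dynamical observables in chaotic systems*, arXiv:2505.09225.

[2] N. R. Smith, Phys. Rev. E **106**, L042202 (2022).

[3] R. Gutiérrez, A. Canella-Ortiz and C. Pérez-Espigares, Phys. Rev. Lett. **131**, 227201 (2023).

[4] A. N. Livšic, Math. Notes **10**, 758 (1971).

[5] L. Barreira, Y. Pesin and J. Schmeling, Chaos **7**, 27 (1997).

[6] M. Pollicott and H. Weiss, Commun. Math. Phys. **240**, 457 (2003).

[7] L. Barreira and V. Saraiva, J. Stat. Phys. **130**, 387 (2008).

[8] K. Nakagawa, Stoch. Dyn. **17**, 1750006 (2017); arXiv:2110.05108.

[9] X. Hou, W. Lin and X. Tian, *Complete realization of multifractal entropy spectra and pressure functions*, arXiv:2605.20617.

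[10] M. Shub and D. Sullivan, Ergodic Theory Dynam. Systems **5**, 285 (1985).

[11] K. Drach and V. Kaloshin, *Unmarked spectral rigidity of expanding circle maps*, arXiv:2511.17452.

[12] R. Leplaideur and J. K. Mengue, *On the selection of subaction and measure for perturbed potentials*, arXiv:2404.02182.

[13] J. De Simoi, V. Kaloshin and M. Leguil, arXiv:1905.00890; O. V. Osterman, arXiv:2208.12244; Z. Ji and J. Xie, arXiv:2205.13258.

[14] M. Tsujii, Nonlinearity **14**, 1011 (2001).

[15] W. Parry and M. Pollicott, Astérisque **187–188** (1990); Y. Kifer, Trans. Amer. Math. Soc. **321**, 505 (1990).

[16] R. Gao, W. Shen and R. Zhang, *Typicality of periodic optimization over an expanding circle map*, arXiv:2501.10949.

[17] M. Shub, Amer. J. Math. **91**, 175 (1969).

[18] A. Berarducci, Trans. Amer. Math. Soc. **352**, 553 (2000).

[19] L. Hörmander, *The Analysis of Linear Partial Differential Operators I* (Springer, 1983), Theorem 7.3.1.
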